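\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\Area}{Area}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[From a Rips construction to Dehn functions of normal subgroups]{From a Rips construction with finitely presented kernel to Dehn functions of normal subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every group of type $F_3$ is a quotient of a hyperbolic group by a finitely presented normal subgroup, and we estimate the Dehn function of such a subgroup in terms of fillings of $2$-cycles in the quotient. It follows that finitely presented normal subgroups of hyperbolic groups can have Dehn functions above any given recursive function. On the other hand, the polynomial bounds of Gersten--Short and Llosa Isenrich extend from free and abelian quotients to nilpotent, hyperbolic, CAT(0) and automatic ones. Among quotients with linear filling length we determine exactly when a polynomial bound holds.
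\end{abstract}

\maketitle

\section{Introduction}

Subgroups of hyperbolic groups need not be hyperbolic, and it is a basic problem to measure how complicated they can be. For finitely generated subgroups the main tool is the construction of Rips \cite{Rip82}, which writes any finitely presented group as $G/N$ with $G$ hyperbolic and $N$ finitely generated. When the quotient is infinite, Rips' kernel is not finitely presented. Finitely presented non-hyperbolic subgroups have been much harder to find. Brady's first example \cite{Bra99} and later ones such as those in \cite{IMM23,LP24,KLI23,IMN26} are kernels of homomorphisms to free abelian groups.

The complexity of a finitely presented group $N$ is measured by its Dehn function $\delta_N(n)$, the largest area of a null-homotopic word of length at most $n$. It is linearly bounded exactly when $N$ is hyperbolic, and Brady \cite{Bra99} asked which Dehn functions occur among subgroups of hyperbolic groups. For a finitely presented normal subgroup $N$ of a hyperbolic group $G$, Gersten and Short \cite{GS02} proved that $\delta_N$ is polynomially bounded if $G/N$ is free, and Llosa Isenrich \cite{Llo24} proved the same if $G/N$ is abelian. Since then, Kropholler, Llosa Isenrich and Soroko \cite{KLS25} have bounded the degree in Brady's example, and Tucker \cite{Tuc26} has given a homological version of the Gersten--Short theorem. As far as we know, it has remained open whether a polynomial bound holds for all finitely presented subgroups of hyperbolic groups. We show that it fails, even for normal subgroups.

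\begin{theorem}\label{thm:large}
For every recursive function $h:\N\to\N$ there is a hyperbolic group with a finitely presented normal subgroup $N$ such that $\delta_N(n)\geq h(n)$ for all sufficiently large $n$.
\end{theorem}

This is best possible: a finitely presented subgroup of a hyperbolic group has solvable word problem, so its Dehn function is recursive. The examples come from a Rips construction with finitely presented kernel.

\begin{theorem}\label{thm:Rips}
A group $Q$ is of type $F_3$ if and only if there is a short exact sequence
\[
1\to N\to G\to Q\to 1
\]
with $G$ hyperbolic and $N$ finitely presented. One can take $G$ to be the fundamental group of a compact non-positively curved cube complex of dimension $3$.
\end{theorem}

To pass from $Q$ to $\delta_N$ we use a function $\Psi_Q(r)$. It is the least $s\geq r$ such that every $2$-cycle of mass at most $2^r$ in the $r$-ball of $Q$ bounds a chain of mass at most $2^s$ in the $s$-ball. Precise definitions of $\Psi_Q$, of filling length and of area-radius pairs are given in Section \ref{sec:filling}.

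\begin{theorem}\label{thm:Dehn}
Let $1\to N\to G\to Q\to 1$ be exact, where $N$ is finitely presented and $Q$ is of type $F_3$ and has linear filling length.
\begin{enumerate}
\item If $(f,g)$ is an area-radius pair for $G$ with $f(n)\geq n$, then there is a $C>1$ such that $\delta_N(n)\preccurlyeq C^{\Psi_Q(Cg(n)+C)}f(n)$.
\item If $G$ is hyperbolic, then $\log\delta_N(2^r)\asymp\Psi_Q(r)$. In particular, $\delta_N$ is polynomially bounded if and only if $\Psi_Q$ is linearly bounded.
\end{enumerate}
\end{theorem}

The case of abelian $Q$ in the next statement recovers Theorems 1.1 and 1.2 of \cite{Llo24}.

\begin{corollary}\label{cor:poly}
Let $1\to N\to G\to Q\to 1$ be an exact sequence of finitely presented groups, with $Q$ virtually nilpotent, hyperbolic, CAT(0) or automatic. For every area-radius pair $(f,g)$ for $G$ with $f(n)\geq n$ there is a $C>1$ with $\delta_N(n)\preccurlyeq C^{g(n)}f(n)$. If $G$ is hyperbolic, then $\delta_N$ is polynomially bounded.
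\end{corollary}

Without the assumption on filling length we do not determine the growth of $\delta_N$. We prove only a lower bound (Proposition \ref{prop:lower}), which suffices for Theorem \ref{thm:large}. Theorem \ref{thm:Rips} also gives a finitely presented version of one of Rips' original applications.

\begin{corollary}\label{cor:membership}
There is a hyperbolic group with a finitely presented normal subgroup whose membership problem is unsolvable.
\end{corollary}

The proof of Theorem \ref{thm:Rips} starts from a negatively curved $2$-complex whose fundamental group maps onto $Q$ with finitely generated kernel, as in Wise's version of the Rips construction \cite{Wis98}. Ours is a random subcomplex of a finite quotient of a Bourdon building \cite{Bou97}. The obstruction to finite presentability of the kernel is carried by discs consisting of eleven pentagons. We remove it by attaching one cylinder for each such disc, and a counting argument leaves enough room to do this acylindrically.

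Several other ingredients have precedents. HNN extensions along quasiconvex subgroups are used to kill $\ell^2$-homology in \cite{KL24} and \cite[Appendix A]{FLS26}. Identities among the relators of $Q$ give relations in the kernel as in the 1-2-3 Theorem \cite{BBMS00}. The estimate on iterated automorphisms in Section \ref{sec:Dehn} goes back to \cite{GS02}. One dimension lower, Dani and Riley \cite{DR26} relate the distortion of Rips kernels to fillings of loops in $Q$.\vspace{.2cm}

{\noindent\bf Structure.} Section \ref{sec:filling} introduces $\Psi_Q$, bounds it for the groups in Corollary \ref{cor:poly}, and constructs groups of type $F_3$ in which small spheres are very hard to fill. Section \ref{sec:Rips} proves Theorem \ref{thm:Rips} and can be read independently. Section \ref{sec:Dehn} compares $\delta_N$ with fillings in $Q$ and deduces the remaining results.

\section{Filling functions and finiteness properties}\label{sec:filling}

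A group is of type $F_n$ if it has a classifying space with finite $n$-skeleton. For non-decreasing functions we write $f\preccurlyeq g$ if $f(n)\leq Cg(Cn+C)+Cn+C$ for some $C$, and $f\asymp g$ if $f\preccurlyeq g\preccurlyeq f$. Logarithms have base $2$, and we replace $\delta_N(n)$ by $\max\{\delta_N(n),n\}$ throughout. Constants implicit in $O(\cdot)$ may depend on the groups and their presentations.

A pair $(f,g)$ of non-decreasing functions is an \emph{area-radius pair} for a finite presentation if each null-homotopic word of length at most $n$ bounds a van Kampen diagram with at most $f(n)$ faces, all of whose vertices are within distance $g(n)$ of the boundary. A change of presentation replaces $(f,g)$ by $(Cf(Cn+C)+Cn+C,\ Cg(Cn)+C)$, and hyperbolic groups have a pair with $f(n)=O(n\log n)$ and $g(n)=O(\log n)$ \cite[Proposition 2.1 and Lemma 2.2]{GS02}.

A finitely presented group $Q=\langle T\mid R\rangle$ has \emph{linear filling length} if every null-homotopic word of length $n$ can be turned into the empty word, through words of length $O(n)$, by inserting and deleting subwords $tt^{-1}$ ($t\in T^{\pm1}$) and $\rho\in R$. This property is a quasi-isometry invariant; see \cite{Ril07}.

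Suppose that $Q$ is of type $F_3$. The $2$-cells of its simply connected Cayley complex are the translates $qc_\rho$ of cells $c_\rho$, $\rho\in R$, based at $1$. Attach finitely many free orbits of $3$-cells to make the complex $2$-connected, and choose representatives for these orbits too. An integral chain has \emph{size at most $r$} if it is a sum of at most $2^r$ terms $\pm qc$, where $c$ is a representative and $q$ has word length $|q|\leq r$.

\begin{definition}
$\Psi_Q(r)$ is the least integer $s\geq r$ such that every $2$-cycle of size at most $r$ is the boundary of a $3$-chain of size at most $s$.
\end{definition}

Equivariant chain maps and chain homotopies increase size by at most a constant. Hence, up to $\asymp$, one can compute $\Psi_Q$ in any $2$-connected complex with a free cocompact action of $Q$, and $\Psi_Q$ is unchanged on passing to a subgroup of finite index.

An \emph{identity} $\xi$ is an equation $\prod_{i=1}^m u_i\rho_i^{\epsilon_i}u_i^{-1}=1$ in the free group $F(T)$, with $\rho_i\in R$ and $\epsilon_i=\pm1$. It has \emph{size at most $r$} if $m\leq 2^r$ and all $|u_i|\leq r$. It defines a $2$-cycle $[\xi]=\sum\epsilon_iu_ic_{\rho_i}$. By the Hurewicz theorem every $2$-cycle arises in this way, and linear filling length makes this quantitative. Fix a geodesic word $u_q$ for each $q\in Q$. For the edge $e$ from $q$ to $qt$, $t\in T$, put $\lambda_e=u_qtu_{qt}^{-1}$.

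\begin{lemma}\label{lem:D}
If $Q$ has linear filling length, then there is a linear map $D$ from $1$-chains to $2$-chains with the following properties. For an edge $e$ starting at $q$, the chain $D(e)$ has size $O(|q|+1)$. For $c=qc_\rho$, the cycle $c-D(\partial c)$ comes from an identity of size $O(|q|+1)$.
\end{lemma}
\begin{proof}
Reduce $\lambda_e$ to the empty word through words of length $O(|q|+1)$. We may assume that no word is repeated, so there are $2^{O(|q|+1)}$ moves. This writes $\lambda_e$ as a product of at most that many conjugates of relators, with conjugators of length $O(|q|+1)$. Let $D(e)$ be the corresponding chain. The required identity expresses that $u_q\rho u_q^{-1}$ is freely equal to the product of the $\lambda_e^{\pm1}$ along $\partial c$.
\end{proof}

By a \emph{combing} of a group $\Gamma$ we mean a Lipschitz map $\Gamma\times\N\to\Gamma$, $(x,j)\mapsto p_x(j)$, such that $p_x(0)=1$ and $p_x(j)=x$ for $j\geq C|x|$, where $C$ is a constant. CAT(0) groups and automatic groups have combings, and in a hyperbolic group any choice of geodesics is one. Groups with a combing are of type $F_n$ for all $n$ \cite{Alo92}.

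\begin{lemma}\label{lem:cone}
Let $\Gamma$ have a combing. There is a finite set $\mathcal C$ of $2$-cycles in its Cayley complex with the following property. Every $2$-cycle $\gamma$ of $\ell^1$-norm $m$ in the ball of radius $d\geq1$ is a sum of $O(md)$ cycles $p_x(j)\gamma'$, where $\gamma'\in\mathcal C$ and $x$ is a vertex of the support of $\gamma$.
\end{lemma}
\begin{proof}
Let $K$ be the support of $\gamma$ and let $\ell=\lceil Cd\rceil$. The combing defines a map on the vertices of $K\times[0,\ell]$, where the interval is subdivided at the integers. Extend it over the $2$-skeleton by paths of bounded length and diagrams of bounded area, so that it is constant on $K\times\{0\}$ and the inclusion on $K\times\{\ell\}$. Then $\gamma$ is the sum, with signs and multiplicities, of the images of the boundaries of the prisms $c\times[j,j+1]$.
\end{proof}

\begin{lemma}\label{lem:linear}
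If a finitely generated group $Q$ has a combing or is virtually nilpotent, then it has linear filling length and $\Psi_Q(r)\asymp r$.
\end{lemma}
\begin{proof}
Suppose that $Q$ has a combing. Lemma \ref{lem:cone} gives the bound on $\Psi_Q$. Let $t_1\cdots t_n$ be null-homotopic and let $w_i$ be a word following the combing path of $t_1\cdots t_i$. We can pass from $w_it_{i+1}\cdots t_n$ to $w_{i+1}t_{i+2}\cdots t_n$ across a ladder of loops of bounded length, one rung at a time. All words that occur have length $O(n)$.

In the second case we may assume that $Q$ is a lattice in a simply connected nilpotent Lie group $L$. Linear filling length is \cite[Corollary B.1]{GHR03}. Use exponential coordinates adapted to the lower central series of $L$. For $r\geq1$, the $r$-ball is comparable to a box $\{|x_i|\leq r^{w_i}\}$, up to multiplying $r$ by constants \cite{Gui73}. Hence the contraction $x\mapsto tx$, $0\leq t\leq1$, keeps the $r$-ball inside a ball of radius $O(r)$. Its Lipschitz constant there is polynomial in $r$, because a left invariant metric and its inverse have polynomial coefficients. Cone off a cycle of size $r$ in a $Q$-invariant triangulation of $L$. The Federer--Fleming deformation theorem \cite[Theorem 10.3.3]{Eps92} replaces the cone by a cellular filling of comparable mass in a bounded neighbourhood of it. This filling has size $O(r)$.
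\end{proof}

We now construct the quotients needed for Theorem \ref{thm:large}. They are graph-wreath products in the sense of \cite{KM16}, built from a counter machine that halts from every configuration. Such machines are also used to produce large Dehn functions in \cite{KMS17}.

We need two finiteness results. The first is Brown's criterion \cite{Bro87}: a group is of type $F_3$ if it acts on a contractible complex with finitely many orbits of cells, and the stabiliser of each $d$-cell, $d\leq 2$, is of type $F_{3-d}$. The second concerns a finite disjoint union $\Omega\subset\Z^l$ of orthants, that is, of isometric copies of sets $\N^k$. Let $\operatorname{pei}(\Omega)$ be the group of permutations of $\Omega$ that are isometric on each piece of some finite partition into orthants. If exactly $m$ of the orthants of $\Omega$ have the maximal rank, then $\operatorname{pei}(\Omega)$ is of type $F_{m-1}$, by a theorem of Bieri and Sach \cite[Theorem A]{BS16}.

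\begin{proposition}\label{prop:examples}
For every recursive function $h$ there is a group $Q$ of type $F_3$ with identities $\xi_n$ of size $O(n^2)$ such that every $3$-chain bounded by $[\xi_n]$ has size at least $h(n)-O(1)$.
\end{proposition}
\begin{proof}
\emph{The machine.} In each non-terminal state, a counter machine either increases a counter, or tests a counter for zero and decreases it if it is positive. It then moves to a state determined by the outcome. Counter machines compute all recursive functions \cite{Min67}, so some machine $\mathcal M_0$ halts on every input $n$ after at least $h(n)$ steps. Add counters $I$ and $L$, a clock, and an auxiliary counter for copying. Let $\mathcal M$ repeat the following round.
\begin{itemize}
\item[(a)] Empty all counters except $I$ and $L$. Increase $L$. Copy $I$ to the input of $\mathcal M_0$, and $L$ to the clock.
\item[(b)] Run $\mathcal M_0$, decreasing the clock at each step. Stop if $\mathcal M_0$ halts. Start a new round if the clock is empty.
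\end{itemize}
Part (a) is a finite sequence of loops, each of which runs a counter down to zero. So from any configuration $\mathcal M$ either stops or reaches the start of a round. From then on $I$ has the same value at the start of each round, while $L$ grows. Thus $\mathcal M$ stops from every configuration. From the configuration $\omega_n$ at the start of a round, with $I=n$ and all other counters empty, it needs at least $h(n)$ steps.

Record the parity of the number of steps in the state. Then every step changes the state, and there are two terminal states. The configurations form a set $\Omega=\N^k\times\{1,\dots,m\}$ with $m\geq4$. Fix a terminal configuration $\omega$. The group $J=\operatorname{pei}(\Omega)$ and the stabiliser $J_0=\operatorname{pei}(\Omega\setminus\{\omega\})$ of $\omega$ are of type $F_3$.

Each outcome of each instruction is a translation between two disjoint orthants. Extend it to an involution in $J$ that fixes all other points. For the terminal states $s,s'$, take also the involutions $(x,s)\leftrightarrow(x,s')$ and $(x,s)\leftrightarrow(x+e_i,s')$, $1\leq i\leq k$. Let $F$ be the free group on all these involutions and $\mu:F\to J$ the natural map. Then $F$ acts transitively on $\Omega$. Each generator changes the remaining running time by at most $1$, so
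\begin{equation}\label{eq:slow}
\mu(f)\omega=\omega_n\quad\Longrightarrow\quad |f|\geq h(n).
\end{equation}
On the other hand, a single element of $J$ sends $\omega_n$ to $\omega_{n+1}$ for every $n$. So there are $j_n\in J$ of length $O(n)$ with $j_n\omega=\omega_n$.

\emph{The group.} In $P=J\times J\times F$ consider the subgroups
\[
H_1=\{(j,\mu(f),f)\},\qquad H_2=\{(j,j,f)\},\qquad H_3=J_0\times J\times F.
\]
They are of type $F_3$, and so are $H_1\cap H_2=\{(\mu(f),\mu(f),f)\}\cong F$ and $H_1\cap H_3\cong H_2\cap H_3\cong J_0\times F$. We have $P=H_1H_2$, and $H_1\cap H_2$ is transitive on $P/H_3=\Omega$. Hence $P$ is transitive on $\prod_iP/H_i$. Put
\[
Q=\bigl(F(P/H_1)\times F(P/H_2)\times F(P/H_3)\bigr)\rtimes P.
\]
This group acts on the product $\mathcal T$ of the Cayley trees of the three free groups with finitely many orbits of cubes. The stabilisers are conjugates of $P$ and of intersections of the $H_i$. So $Q$ is of type $F_3$.

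Let $x_i$ be the free generator given by the coset $H_i$. We present $Q$ by adding to a product presentation of $P$ the generators $x_i$, finitely many relators saying that $x_i$ commutes with $H_i$, and the three relators $[x_i,x_{i'}]$. The orbit map extends to an equivariant cellular map from the Cayley complex to $\mathcal T$. It sends the cells of the last three relators to squares, and the other $2$-cells into the $1$-skeleton. Extend it equivariantly over the $3$-cells.

\emph{The identities.} Put $a=(j_n,1,1)$, $b=(1,j_n,1)$ and $z=ax_3a^{-1}$. The letters of $a$ commute with $x_1$, and those of $b$ commute with $x_3$. With $O(n^2)$ commutations, $ab$ becomes a product of $O(n)$ generators of $H_2$. Hence $[x_1,z]$ and $[x_2,z]$ have diagrams of area $O(n^2)$, each containing exactly one cell of the form $[x_i,x_{i'}]$. The six faces of a cube give an identity among the words $[x_1,x_2]$, $[x_1,z]$ and $[x_2,z]$. Substituting these diagrams gives an identity $\xi_n$ of size $O(n^2)$. The image of $[\xi_n]$ in $\mathcal T$ is the boundary of the cube $\kappa_n$ spanned at the base vertex by $x_1,x_2,z$.

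Since $\mathcal T$ is contractible and $3$-dimensional, every filling of $[\xi_n]$ maps to $\kappa_n$. So it contains a cell $q\zeta$, with $\zeta$ an orbit representative, whose image involves $\kappa_n$. Let $\kappa$ be the cube spanned by $x_1,x_2,x_3$. Then $qq_0\kappa=\kappa_n$ for some $q_0$ in a fixed finite set. The action preserves the orientations of edges, so $qq_0=(\mu(f),\mu(f),f)$ with $\mu(f)\omega=\omega_n$. The projection $Q\to F$ does not increase length, and \eqref{eq:slow} gives $|q|\geq h(n)-O(1)$.
\end{proof}

\section{From pentagon complexes to finite presentability of kernels}\label{sec:Rips}

In this section $Q$ is of type $F_3$, and $Y$ is a finite connected simplicial complex with $\pi_1Y=Q$ and $\pi_2Y=0$. The notation $y\in\tau$ always means that $y$ is a vertex of a simplex $\tau$ of $Y$. We will construct a complex $X$ over $Y$ in which the parts lying over the different simplices all have the same fundamental group. This group will be the kernel.

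\subsection{Preliminary definitions and results}

Let $A$ be a finite set in which every element has a \emph{type} in $\Z/5$. A \emph{vertex}, \emph{edge} or \emph{face} is a subset of $A$ with $3$, $4$ or $5$ elements, respectively, whose types are distinct and cyclically consecutive. With incidence given by inclusion, these form a $2$-complex $B(A)$ whose faces are pentagons. An edge is the union of its two vertices, and a face is the union of any two of its edges. If a vertex misses the types $i$ and $i+1$, then its link is the complete bipartite graph on the elements of these two types.

The complex $\Pi=B(\Z/5)$ is a single pentagon. A \emph{pentagon complex} is a finite $2$-complex with a map to $\Pi$ that sends each closed cell isomorphically onto a closed cell, called its type. \emph{Morphisms} are maps over $\Pi$. A \emph{hole} is a closed edge path that maps bijectively onto $\partial\Pi$ and bounds no face. The complex $B(A)$ has no holes, because along such a path the four edges containing an element of type $i$ all contain the same one.

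For a pentagon complex $Z$, a \emph{$Z$-pattern on $A$} is a subcomplex $K\subseteq B(A)$ with a morphism $K\to Z$. Its restriction to $A'\subseteq A$ is $K|A'=K\cap B(A')$. An \emph{embedding} of $K$ in a $Z$-pattern $V$ on $\Omega$ is a type preserving injection $\alpha:A\to\Omega$ that identifies the pattern $K$ with the whole of $V|\alpha(A)$.

\begin{lemma}\label{lem:geometry}
Let $V$ be a subcomplex of $B(\Omega)$, and make each face a regular right-angled hyperbolic pentagon. Then $V$ is locally CAT($-1$), and $V|A$ is locally convex in $V$ for all $A\subseteq\Omega$. If $|A|\leq5$ and $V|A$ has no holes, then the components of $V|A$ are contractible.
\end{lemma}
\begin{proof}
The vertex links of $V$ are simple bipartite graphs with edges of length $\pi/2$, and those of $V|A$ are induced subgraphs of them. This gives the first two assertions. Let $|A|\leq5$. If all five types occur in $A$, then $V|A$ is a subcomplex of a pentagon other than its boundary. Otherwise $V|A$ is a simple graph with at most two edges.
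\end{proof}

The next lemma is an analogue of the extension property of random graphs.

\begin{lemma}\label{lem:saturated}
For every pentagon complex $Z$ and every $k$ there is an $\varepsilon>0$ such that the following holds for all large $M$. On a set $\Omega$ with $M$ elements of each type there is a $Z$-pattern $V$ such that, whenever $K$ is a $Z$-pattern on a set $A$ with $|A|\leq k$ and $A'\subseteq A$, each embedding of $K|A'$ in $V$ extends to at least $(\varepsilon M)^{|A\setminus A'|}$ embeddings of $K$.
\end{lemma}
We call such a pattern \emph{$k$-saturated}.
\begin{proof}
Label each cell of $B(\Omega)$, independently and uniformly at random, by a cell of $Z$ of the same type or by a blank. Put a cell in $V$ if the labels on its closure are not blank and define a morphism to $Z$. Let $\eta=(|Z|+1)^{-2^k}$, where $|Z|$ is the number of cells of $Z$.

Fix $A'\subseteq\Omega$ with $|A'|<k$, a new element $*$ of some type, and prescribed labels for the cells of $B(A'\sqcup\{*\})$ that contain $*$. Each element of $\Omega\setminus A'$ of that type realises the prescription with probability at least $\eta$, and these events are independent. By Hoeffding's inequality, the probability that fewer than $\eta M/2$ of them occur decays exponentially in $M$. There are $O(M^k)$ choices of the data, so for large $M$ some labelling realises every prescription at least $\eta M/2$ times. Take $\varepsilon=\eta/2$. To extend an embedding, add one element at a time, prescribing the image in $Z$ for new cells of $K$ and a blank for the other new cells.
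\end{proof}

A \emph{colouring} of a pentagon complex $K$ assigns to each vertex a vertex of $Y$, so that the colours on each cell span a simplex. Colourings are the same as morphisms to the complex $Z_Y$ whose cells are the coloured closed cells of $\Pi$. A \emph{coloured pattern} is a $Z_Y$-pattern. Let $K_\tau$ be the subcomplex of cells all of whose colours lie in $\tau$.

Fix $y\in\tau$. A \emph{spoke} at a vertex $v$ of $K_\tau$ is an edge from $v$ to a vertex of colour $y$. A \emph{cap} on an edge $e$ of $K_\tau$ is a face containing $e$ whose three vertices outside $e$ have colour $y$.

\begin{definition}
A coloured complex $K$ is \emph{rich} if, for all $y\in\tau$ and all vertices $v$ of $K_\tau$,
\begin{enumerate}
\item there is a spoke at $v$, and
\item any two edges of $K_\tau$ at $v$ of the same type, possibly equal, have caps whose second edges at $v$ coincide.
\end{enumerate}
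\end{definition}

\begin{lemma}\label{lem:rich}
The complex $Z_Y$ is rich. If $Z$ is rich, then so are its finite covers and all $6$-saturated $Z$-patterns.

If $K$ is rich and $y\in\tau$, then the inclusion $K_\tau^{(1)}\to K_\tau$ is homotopic, relative to $K_y^{(1)}$, to a retraction $\varrho$ onto $K_y^{(1)}$. The track of each edge under this homotopy lies in a union of at most seven faces. In particular, the pair $(K_\tau,K_y)$ is $1$-connected.
\end{lemma}
\begin{proof}
Richness of $Z_Y$ is immediate, and spokes and caps lift to covers. In a saturated $Z$-pattern, let $e,e'$ be as in (2), and let $*$ be a new element of the type that they miss. If $e\neq e'$, the faces $e\cup\{*\}$ and $e'\cup\{*\}$ meet exactly in the edge $v\cup\{*\}$. Mapping them to suitable caps in $Z$ defines a pattern on at most six elements, and saturation gives (2). The case $e=e'$ and condition (1) are obtained in the same way.

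Now let $K$ be rich. Call two spokes at $v$ adjacent if they lie on a face whose vertices other than $v$ have colour $y$. By (2), each spoke is adjacent to one of the other type, and two spokes of the same type have a common neighbour. So any two spokes at $v$ are connected by at most three adjacencies. Move each vertex outside $K_y$ along a chosen spoke. Move each edge outside $K_y$ across a cap. At each of its ends outside $K_y$, use at most three more faces to pass from the spoke in the cap to the chosen one.
\end{proof}

Let $K$ be a coloured pattern on $A$ with $K=K_\tau$, and let $y\in\tau$. Let $A^*$ be obtained from $A$ by adding one new element $*_i$ of each type. The \emph{$y$-cone} $K^*$ is the pattern on $A^*$ obtained from $K$ by adding the closed faces
\begin{itemize}
\item $e\cup\{*_i\}$ for each edge $e$ of $K$ missing the type $i$ (the \emph{side face} of $e$), and
\item $v\cup\{*_i,*_{i+1}\}$ for each vertex $v$ of $K$ missing the types $i,i+1$ (the \emph{corner face} of $v$).
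\end{itemize}
All new vertices get the colour $y$. Note that $K^*|A=K$.

A \emph{$y$-flower} $\Phi$ is the $y$-cone on a single coloured face $\sigma$. It consists of the cells of $B(\sigma^*)$ that contain no new element, one new element, or exactly two new elements of consecutive types. It is a disc, formed by $\sigma$ and a ring of ten pentagons around it. Its interior vertices are the five vertices of $\sigma$, and $\partial\Phi$ is a circle of length $25$ and colour $y$. By this description, if $\sigma$ is a face of $K$, then $K^*|\sigma^*$ is the flower on $\sigma$. Up to isomorphism there are only finitely many flowers.

\subsection{Proof of Theorem \ref{thm:Rips}}

The construction rests on two lemmas. The first says that few flowers account for all the relations that we need to kill. The second provides the bases of the cylinders that will kill them.

\begin{lemma}\label{lem:flowers}
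Let $V$ be a $185$-saturated coloured pattern on a set with $M$ elements of each type, and let $y\in\tau$. Then $V_y$ and $V_\tau$ are non-empty and connected, and $\pi_1V_y\to\pi_1V_\tau$ is onto. Its kernel is normally generated by the boundaries of at most $36M^5$ $y$-flowers embedded in $V$.
\end{lemma}

\begin{lemma}\label{lem:E}
Every flower $\Phi$ is a restriction of a coloured pattern $E=\Phi\cup E^\circ$ without holes, where $E^\circ$ is rich and $E^\circ\cap\Phi=\partial\Phi$.
\end{lemma}

We first deduce the theorem from these lemmas, and prove them afterwards.

\begin{proof}[Proof of Theorem \ref{thm:Rips}]
Hyperbolic groups are of type $F_3$, and the quotient of a group of type $F_3$ by a finitely presented normal subgroup is of type $F_3$ \cite[Theorem 7.2.21]{Geo08}. It remains to construct $G$ from $Y$.

\emph{The complex.} For each of the finitely many flowers fix a pattern $E$ as in Lemma \ref{lem:E}. If $\Phi$ is a $y$-flower, let $E^\flat$ be the same complex with the five interior vertices of $\Phi$ recoloured by $y$. This is a colouring, because every cell containing one of these vertices lies in $\Phi$. Choose $k\geq185$ so that all the patterns $E$ live on sets with at most $k$ elements. Let $V$ be a $k$-saturated coloured pattern from Lemma \ref{lem:saturated}, with $M$ large.

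List the embedded flowers given by Lemma \ref{lem:flowers}, for all pairs $y\in\tau$, as $\Phi_1,\dots,\Phi_p$. Then $p\leq cM^5$, where $c$ depends only on $Y$. Let $E_j$ be the pattern chosen for $\Phi_j$, and let $A_j$ be its underlying set. By saturation, the embedding of $\Phi_j$ extends to an embedding $\alpha_j$ of $E_j$ in $V$. Having chosen all the $\alpha_j$, we choose embeddings $\beta_j$ of $E_j^\flat$ in $V$ one after another, so that
\begin{equation}\label{eq:five}
|\beta_j(A_j)\cap\alpha_i(A_i)|\leq5\ \text{ for all }i,\qquad |\beta_j(A_j)\cap\beta_i(A_i)|\leq5\ \text{ for all }i<j.
\end{equation}
There are at least $(\varepsilon M)^{|A_j|}$ embeddings of $E_j^\flat$. At most
\[
2p\,k^{12}M^{|A_j|-6}\leq 2ck^{12}M^{|A_j|-1}
\]
of them violate \eqref{eq:five}. Since $c$, $k$ and $\varepsilon$ do not depend on $M$, the choice is possible when $M$ is large. Form $X$ from $V$ by attaching the cylinders $E_j\times[0,1]$, along $\alpha_j$ at $0$ and along $\beta_j$ at $1$. The complex $V$ is connected, because $Y$ and all the $V_\tau$ are. Put $G=\pi_1X$.

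\emph{Hyperbolicity.} Cutting each pentagon into five squares makes $V$ a non-positively curved square complex and the attaching maps local isometries. So $X$ is a compact non-positively curved cube complex of dimension $3$. We now return to the hyperbolic metric on $V$. By Lemma \ref{lem:geometry}, $G$ is the fundamental group of a finite graph of groups with hyperbolic vertex group $\pi_1V$ and quasiconvex edge groups, with one edge for each component of each $E_j$. By the Bestvina--Feighn combination theorem \cite{BF92} (see also \cite{Kap01}), such a group is hyperbolic if all segments of some fixed length in the Bass--Serre tree have trivial pointwise stabiliser.

An edge of the tree at the vertex fixed by $\pi_1V$ is given by an attaching map and a component of the preimage of its image in $\widetilde V$. These components are convex. Suppose that $1\neq g\in\pi_1V$ fixes two distinct such edges, one of which comes from $\beta_j$. The unique axis of $g$ in the CAT($-1$) space $\widetilde V$ lies in both components. As they intersect, they belong to different attaching maps. By \eqref{eq:five}, the axis therefore projects to an essential loop in $V|A$ for some $A\subseteq\beta_j(A_j)$ with $|A|\leq5$. Since $E_j$ has no holes, this contradicts Lemma \ref{lem:geometry}. In any segment of length three, one end of the middle edge comes from some $\beta_j$. So these segments have trivial stabilisers, and $G$ is hyperbolic.

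\emph{The parts over simplices.} Put $E_j(\tau)=(E_j)_\tau\cap(E_j^\flat)_\tau$ and
\[
X_\tau=V_\tau\cup\bigcup_j E_j(\tau)\times[0,1].
\]
These connected subcomplexes cover $X$. They satisfy $X_\tau\cap X_{\tau'}=X_{\tau\cap\tau'}$, where $X_\emptyset=\emptyset$. We claim that $\pi_1X_y\to\pi_1X_\tau$ is an isomorphism whenever $y\in\tau$.

If $\Phi_j$ is a $y$-flower, then $X_y$ contains both the annulus $\partial\Phi_j\times[0,1]$ and the recoloured disc $\beta_j(\Phi_j)$. So $\alpha_j(\partial\Phi_j)$ is null-homotopic in $X_y$. By Lemma \ref{lem:flowers} and van Kampen's theorem, $\pi_1X_y\to\pi_1(X_y\cup V_\tau)$ is an isomorphism.

Next we show that $(E_j(\tau),E_j(y))$ is $1$-connected for every $j$. If the colour of $\partial\Phi_j$ is not in $\tau$, then $E_j(\tau)=(E_j^\circ)_\tau$. Otherwise $E_j(\tau)$ is obtained from $(E_j^\circ)_\tau$ by adding some interior vertices of $\Phi_j$ with their corner faces, then some edges of the central face with their side faces, and possibly the central face. The first two steps do not change the homotopy type, and the last attaches a $2$-cell. Together with Lemma \ref{lem:rich}, this shows that $(E_j^\circ)_y\to E_j(\tau)$ is bijective on $\pi_0$ and surjective on $\pi_1$. This holds also for $\tau=y$, so the same is true of $E_j(y)\to E_j(\tau)$.

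It follows that the product pairs $(E_j(\tau),E_j(y))\times([0,1],\{0,1\})$ are $2$-connected. The complex $X_\tau$ is obtained from $X_y\cup V_\tau$ by attaching these pairs, which does not change the fundamental group. This proves the claim.

\emph{The exact sequence.} Consider the homotopy colimit of the $X_\tau$ over the poset of simplices of $Y$. Its projection to $X$ is a homotopy equivalence, because for each cell of $X$ there is a least $\tau$ such that $X_\tau$ contains it. Replacing each $X_\tau$ by the classifying space of its fundamental groupoid does not change the fundamental group of the homotopy colimit. By the claim, all maps in the new diagram are homotopy equivalences. For such a diagram, the map from the homotopy colimit to the order complex of the poset is a quasifibration \cite[\S1, lemma in the proof of Theorem B]{Qui73}. Here the base is $Y$ and the fibre is a $K(\pi_1X_y,1)$. Since $\pi_2Y=0$, we obtain an exact sequence
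\[
1\to\pi_1X_y\to G\to Q\to1.
\]
The complex $X_y$ is finite, so the kernel is finitely presented.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flowers}]
By saturation $V_y$ is non-empty. Let $v,v'$ be vertices of $V_y$ and put $A=v\cup v'$. Adding the complexes $B(v^*)$ and $B(v'^*)$, coloured by $y$, to $V|A$ gives a pattern on $A^*$ that restricts to $V|A$. In it, $v=\{a_1,a_2,a_3\}$ is joined through $\{a_2,a_3,*_4\}$ and $\{a_3,*_4,*_5\}$ to the face $\{*_1,\dots,*_5\}$, and likewise for $v'$. Saturation shows that $V_y$ is connected. By Lemma \ref{lem:rich}, $V_\tau$ is connected and $\pi_1V_y\to\pi_1V_\tau$ is onto.

Let $\varrho$ be the retraction from Lemma \ref{lem:rich}. A loop in $V_y^{(1)}$ that is null-homotopic in $V_\tau$ is a product of conjugates of boundaries of faces of $V_\tau$. Applying $\varrho$, we see that the kernel is normally generated by the loops $\varrho(\partial\sigma)$, where $\sigma$ runs through the at most $M^5$ faces of $V_\tau$.

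Each loop $\lambda=\varrho(\partial\sigma)$ is null-homotopic in a union $K\subseteq V_\tau$ of at most $1+5\cdot7=36$ faces. These involve a set $A$ of at most $180$ elements. By saturation, the inclusion of $A$ extends to an embedding of $(V|A)\cup K^*$ in $V$, where $K^*$ is the $y$-cone. This restricts to embeddings of the flowers on the faces of $K$. They lie in $V_\tau$, so their boundaries belong to the kernel. It suffices to show that $\lambda$ lies in the normal closure of these boundaries in $\pi_1V_y$.

Define $\nu:K^{(1)}\to(K^*)_y$ as follows. Send a vertex $v$ to the midpoint of the edge opposite to $v$ in its corner face. For an edge $e$ with ends $v,v'$, the side face of $e$ and the corner faces of $v$ and $v'$ form a strip of three pentagons. Send $e$ to the arc from $\nu(v)$ to $\nu(v')$ in the boundary of this strip that avoids $e$. Then $\nu$ sends the boundary of each face of $K$ to the boundary of its flower. So $\nu(\lambda)$ is a product of conjugates of flower boundaries and their inverses. The strips of the edges of $\lambda$ have colour $y$, so they give a homotopy from $\lambda$ to $\nu(\lambda)$ in $V_y$.
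\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:E}]
We first find a rich pentagon complex $Z$ without holes. Let $W$ be a $6$-saturated coloured pattern on a set $\Omega$. It is rich, and it has a monochromatic face of each colour. A hole of $W$ is the boundary of a face $\sigma$ of $B(\Omega)$ that is not in $W$. Map $\Omega$ to $\sigma^*$ by fixing $\sigma$ and sending all other elements of type $i$ to $*_i$. This sends $W$ into the complement of the open face $\sigma$ in $B(\sigma^*)$. The complex $B(\sigma^*)$ is a closed connected surface of Euler characteristic $40-80+32<0$. So the complement has free fundamental group, in which $\partial\sigma$ is non-trivial. Free groups are residually finite, so $W$ has a finite cover in which no lift of $\partial\sigma$ is closed. Let $Z$ be the fibre product of these covers over all holes of $W$. Then $Z$ has no holes, is rich, and has a monochromatic face of each colour.

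Now let $\Phi$ be a $y$-flower. Map $\partial\Phi$ to a face of $Z$ of colour $y$, preserving types. This makes $\partial\Phi$ a $Z$-pattern on the ten elements underlying $\Phi$. Embed it in a $10$-saturated $Z$-pattern $E'$. Then $E'$ is rich, and it contains no interior vertex of $\Phi$. Each hole of $E'$ maps to the boundary of a face of $Z$, so we can add the missing face and extend the morphism to $Z$ over it. Let $E^\circ$ be the result of filling all holes. It has the same vertices and edges as $E'$, so it is rich and it still restricts to $\partial\Phi$ on the ten elements.

Put $E=\Phi\cup E^\circ$. A hole of $E$ would have to pass through an interior vertex of $\Phi$, along two edges of $\Phi$ of different types. The union of these edges is a face of $\Phi$, and the path would be its boundary. So $E$ has no holes.
\end{proof}

\section{Dehn functions of normal subgroups}\label{sec:Dehn}

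Let $1\to N\to G\xrightarrow{\pi}Q\to1$ be exact, with $N=\langle S\mid R_N\rangle$ finitely presented and $Q=\langle T\mid R\rangle$ of type $F_3$. Lift $T$ to $G$. For $t\in T^{\pm1}$, choose an endomorphism $\phi_t$ of $F(S)$ that induces $x\mapsto txt^{-1}$ on $N$. For $\rho\in R$, choose $W_\rho\in F(S)$ equal to $\rho$ in $G$. Then $G$ has the presentation
\begin{equation}\label{eq:presentation}
\langle S,T\mid R_N,\quad tat^{-1}\phi_t(a)^{-1}\ (a\in S,\ t\in T^{\pm1}),\quad W_\rho^{-1}\rho\ (\rho\in R)\rangle.
\end{equation}
The map $\pi$ induces a chain map $\pi_*$ between Cayley complexes which kills the faces of the first two kinds. For a word $u=t_1\cdots t_l$ put $\phi_u=\phi_{t_1}\circ\dots\circ\phi_{t_l}$. Each $\phi_t$ multiplies lengths of words, and areas of null-homotopic words in $N$, by at most a constant. So $\phi_u$ multiplies them by at most $2^{O(|u|)}$.

Theorem \ref{thm:Dehn} combines the following two estimates.

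\begin{proposition}\label{prop:upper}
If $Q$ has linear filling length, then there is a constant $C$ with the following property. If a word $w$ in $S^{\pm1}$ has a van Kampen diagram over \eqref{eq:presentation} of area $m$ and radius at most $r$, where $r\geq1$, then $\Area_N(w)\leq m\,2^{C\Psi_Q(Cr)}$.
\end{proposition}

\begin{proposition}\label{prop:lower}
If $G$ is hyperbolic, then there is a constant $C$ such that, for every identity $\xi$ for $Q$ of size at most $r$, where $r\geq1$, the cycle $[\xi]$ bounds a chain of size at most $C\log\delta_N(2^{Cr})$.
\end{proposition}

As in the previous section, we first derive the theorem.

\begin{proof}[Proof of Theorem \ref{thm:Dehn}]
Part (1) follows from Proposition \ref{prop:upper}, after transferring the area-radius pair to \eqref{eq:presentation}. Let $G$ be hyperbolic. Taking $f(n)=O(n\log n)$ and $g(n)=O(\log n)$ in (1) gives $\log\delta_N(2^r)\preccurlyeq\Psi_Q(r)$. Conversely, let $\gamma=\sum m_cc$ be a $2$-cycle of size at most $r$. Since $D(\partial\gamma)=0$, we have $\gamma=\sum m_c(c-D(\partial c))$. By Lemma \ref{lem:D}, this is a sum of at most $2^r$ cycles coming from identities of size $O(r)$. Filling each of them by Proposition \ref{prop:lower} gives $\Psi_Q(r)\preccurlyeq\log\delta_N(2^r)$.
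\end{proof}

Both propositions use the following way of turning identities for $Q$ into relations in $N$.

\begin{lemma}\label{lem:lift}
Let $\xi$ be an identity $\prod_iu_i\rho_i^{\epsilon_i}u_i^{-1}=1$ of size at most $r$, where $r\geq1$. Put $w_\xi=\prod_i\phi_{u_i}(W_{\rho_i})^{\epsilon_i}$. Then $w_\xi$ has length $2^{O(r)}$ and is freely equal to a product of $2^{O(r)}$ conjugates of relators of \eqref{eq:presentation} and their inverses. The conjugators are paths of length $2^{O(r)}$ that project into a ball of radius $O(r)$ about $1\in Q$. The $2$-chain of this product is sent to $-[\xi]$ by $\pi_*$.
\end{lemma}
\begin{proof}
Put $g_i=u_i\rho_i^{\epsilon_i}u_i^{-1}$. One relator of the third kind turns $g_i$ into $u_iW_{\rho_i}^{\epsilon_i}u_i^{-1}$. Then $2^{O(r)}$ relators of the second kind turn this into $\phi_{u_i}(W_{\rho_i})^{\epsilon_i}$, removing the letters of $u_i$ from the inside out. So $\phi_{u_i}(W_{\rho_i})^{\epsilon_i}$ is freely equal to $k_ig_i$, where $k_i$ is the corresponding product of conjugates of relators. Since $\prod g_i$ is freely trivial, $w_\xi$ is freely equal to $\prod_i(g_1\cdots g_{i-1})k_i(g_1\cdots g_{i-1})^{-1}$. This product has the stated properties.
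\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Choose $C_0\geq1$ so that the cycle $c-D(\partial c)$ from Lemma \ref{lem:D} has size at most $C_0r$ whenever $c=qc_\rho$ with $|q|\leq r$. Put $s=\Psi_Q(C_0r)$. Call a word in $S^{\pm1}$ \emph{short} if it has length $2^{O(s)}$. Write $v\approx v'$ if $v^{-1}v'$ is null-homotopic in $N$ with area $2^{O(s)}$. All words in $T^{\pm1}$ and all elements of $Q$ below have length $O(s)$. In particular, the maps $\phi_u$ preserve shortness and $\approx$. Areas add under successive substitutions, so we may perform $2^{O(s)}$ of them at each stage of the proof.

\emph{Words for edges.} Let $\rho$ be an element of $R$ or a word $tt^{-1}$, and put $W_{tt^{-1}}=1$. Then $\phi_\rho(a)=W_\rho aW_\rho^{-1}$ in $N$ for all $a\in S$. Hence, for short $v$,
\begin{equation}\label{eq:move}
\phi_{u\rho u'}(v)\approx\phi_u(W_\rho)\,\phi_{uu'}(v)\,\phi_u(W_\rho)^{-1}.
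\end{equation}
In particular, $\phi_u(v)\approx\phi_{u'}(v)$ if $u$ and $u'$ are freely equal. Let $e$ be the edge from $q$ to $qt$, $t\in T$. As in Lemma \ref{lem:D}, the word $\lambda_e$ can be reduced to the empty word by $2^{O(s)}$ moves through words of length $O(s)$. Applying \eqref{eq:move} to each move gives a short word $b_e$ with $\phi_{\lambda_e}(v)\approx b_evb_e^{-1}$ for all short $v$. Writing $\phi_q=\phi_{u_q}$, we obtain
\begin{equation}\label{eq:edge}
\phi_q\phi_t(v)\approx b_e\,\phi_{qt}(v)\,b_e^{-1}.
\end{equation}
For the reversed edge $\bar e$ put $b_{\bar e}=b_e^{-1}$. Substituting $\phi_{t^{-1}}(v)$ for $v$ shows that \eqref{eq:edge} holds for reversed edges too.

We rewrite edge paths in the Cayley graph of $G$ as words in $S^{\pm1}$. An edge with label $a\in S$ lying over $q$ becomes $\phi_q(a)$. An edge with label in $T$ lying over $e$ becomes $b_e$. This is compatible with concatenation and inversion. The boundary of a face of the first kind becomes a word $\approx1$, and by \eqref{eq:edge} so does that of a face of the second kind. The boundary of a face over $c=qc_\rho$ becomes
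\[
z_c=\phi_q(W_\rho)^{-1}b_{\partial c},
\]
where $b_{\partial c}$ is the product of the $b_e$ along $\partial c$. It remains to deal with these words.

\emph{The words $z_c$ are cheaply central.} Applying \eqref{eq:edge} along $\partial c$, and then \eqref{eq:move}, gives
\[
b_{\partial c}\,\phi_q(v)\,b_{\partial c}^{-1}\approx\phi_q\phi_\rho(v)\approx\phi_q(W_\rho)\,\phi_q(v)\,\phi_q(W_\rho)^{-1}.
\]
So $z_c\phi_q(v)\approx\phi_q(v)z_c$. Taking $v=\phi_{u_q^{-1}}(a)$ gives $z_ca\approx az_c$ for all $a\in S$. Hence $z_c$ commutes with every short word up to $\approx$. For a $2$-chain $\gamma=\sum m_cc$ of size $O(s)$, put $z(\gamma)=\prod z_c^{m_c}$. This word is short, and up to $\approx$ it does not depend on the order of the factors.

\emph{Cycles give trivial words.} For each of the finitely many representative $3$-cells $\zeta$, fix an identity $\xi$ with $[\xi]=\partial\zeta$. Read the free equality of Lemma \ref{lem:lift} starting from the vertex $u_q\in G$, and rewrite both sides. The left side becomes $\phi_q(w_\xi)\approx1$. The right side becomes a bounded product of conjugates of rewritten face boundaries, with short conjugators, and is $\approx z(-q\partial\zeta)$. Hence $z(\partial(q\zeta))\approx1$. Multiplying at most $2^s$ of these relations and reordering, we get $z(\gamma)\approx1$ whenever $\gamma$ bounds a chain of size at most $s$. By the choice of $s$,
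\begin{equation}\label{eq:cycle}
z(c-D(\partial c))\approx1\qquad\text{for }c=qc_\rho\text{ with }|q|\leq r.
\end{equation}

\emph{Correction.} For each positively oriented edge $e$, replace $b_e$ by $b_e\,z(D(e))^{-1}$ in the rewriting. The new factors commute with short words up to $\approx$. So boundaries of faces of the first two kinds still become words $\approx1$. By \eqref{eq:cycle}, the same now holds for faces of the third kind lying over the $r$-ball.

Base the given diagram for $w$ at $1$. Its boundary lies over $1\in Q$, so all its vertices lie over the $r$-ball, and rewriting does not change $w$. Thus $w$ is freely equal to a product of $m$ conjugates of words of area $2^{O(s)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
By Lemma \ref{lem:lift}, the word $w_\xi$ is trivial in $N$. Subtract the chain of Lemma \ref{lem:lift} from the chain of a minimal area diagram for $w_\xi$ over $\langle S\mid R_N\rangle$. This gives a $2$-cycle $\gamma$ in the Cayley complex of $G$ with $\pi_*\gamma=[\xi]$. For a suitable constant $C_1$ put $m=\delta_N(2^{C_1r})\geq2^{C_1r}$. Then $\gamma$ has norm $O(m)$. It is supported in a connected subcomplex $K$ that contains $1$, has $O(m)$ cells, and projects into a ball of radius $O(r)$ about $1\in Q$.

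Apply Lemma \ref{lem:cone} to a geodesic combing of $G$. It writes $\gamma$ as a sum of $O(m^2)$ cycles $x\gamma'$, where $\gamma'\in\mathcal C$ and $x$ lies on a geodesic between two vertices of $K$. In a hyperbolic space, a geodesic lies within distance $O(\log\ell)$ of any path of length $\ell\geq2$ with the same endpoints \cite[Proposition III.H.1.6]{BH99}. So $x$ is within distance $O(\log m)$ of $K$, and $|\pi(x)|=O(r+\log m)=O(\log m)$. Fix a filling of each of the finitely many cycles $\pi_*\gamma'$. The sum of the translates of these fillings by the elements $\pi(x)$ has boundary $[\xi]$ and size $O(\log m)$.
\end{proof}

We finish with the other statements from the introduction.

\begin{proof}[Proof of Theorem \ref{thm:large}]
We may assume that $h$ is positive and non-decreasing. Apply Proposition \ref{prop:examples} to the function $n\mapsto n\,h(2^{n^3})$, and apply Theorem \ref{thm:Rips} to the resulting group $Q$. Fix any finite presentation of the kernel $N$. By Proposition \ref{prop:lower} there is a constant $C$ with
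\[
n\,h(2^{n^3})-C\leq C\log\delta_N(2^{Cn^2})
\]
for all $n\geq1$. Hence $\delta_N(2^{Cn^2})\geq h(2^{n^3})$ for large $n$. Every sufficiently large integer $\ell$ satisfies $2^{Cn^2}\leq\ell<2^{C(n+1)^2}\leq2^{n^3}$ for some such $n$, and then $\delta_N(\ell)\geq h(\ell)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
These quotients are of type $F_3$. Combine Lemma \ref{lem:linear} with Theorem \ref{thm:Dehn}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:membership}]
Collins and Miller \cite{CM99} constructed a group $Q$ with a finite aspherical presentation and unsolvable word problem. Apply Theorem \ref{thm:Rips} to $Q$. An algorithm deciding membership in $N$ would solve the word problem in $G/N=Q$.
\end{proof}

\end{document}
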